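\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newenvironment{proofsect}[1]
 {\vskip0.1cm\noindent{\bf #1.}\hskip0.5cm}{\hfill\rule{1ex}{1.4ex}\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hE}{\widehat{\mathbb{E}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\s}{\sigma}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Localization for supercritical quantum percolation on Galton--Watson trees}
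\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
We consider a quantum particle whose Hamiltonian is the adjacency operator of a supercritical
Galton--Watson tree with leaves. We show that, near criticality, the particle is localized at all
energies: the spectrum is pure point, there is a basis of exponentially decaying eigenfunctions, and
wave packets have exponential tails, uniformly in time. In particular, this holds for percolation on
the $(K+1)$-regular tree whenever $1<Kp\le1+\eps$, with $\eps$ an absolute constant. This proves the
localization form of the quantum percolation conjecture on trees, for which only the absence of
absolutely continuous spectrum was known. We estimate the transmission of waves along a single line
of descent, and pass to the whole tree by interlacing eigenvalues. No Wegner estimate or spectral
averaging is needed.

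\section{Introduction}\label{intro}

We consider the motion of a quantum particle on a Galton--Watson tree with offspring mean $b>1$, when
the shape of the tree is the only source of disorder. We give conditions under which the particle
stays near its starting point for all time, even if the tree is infinite. Our approach is taken from
Barbour \& Collevecchio~\cite{BC}, who build on~\cite{Co06}. They classify a random walk on such a
tree by computing the exponential rate of the probability that it crosses one fixed line of descent,
and comparing this rate with $-\ln b$. We make a comparison of the same kind, in the direction that
corresponds to recurrence, with a transmission amplitude in place of the crossing probability.

The main example is a percolation cluster on a regular tree. Quantum percolation goes back to
de~Gennes, Lafore \& Millot~\cite{dG} and to Kirkpatrick \& Eggarter~\cite{KE}. A basic conjecture
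is that all states remain localized for a range of~$p$ above the classical threshold; for trees, see
the calculation of Harris~\cite{Ha}. Far from the threshold, absolutely continuous spectrum is
present, as shown by Bordenave~\cite{Bo} and by Arras \& Bordenave~\cite{AB}. The closest earlier
result is in a recent preprint of Becker \& Oltman~\cite{BO}, who prove that, on a regular tree,
there is no absolutely continuous spectrum in an interval of~$p$ above the threshold. As they point
out, this gives neither pure point spectrum nor dynamical localization. For the Anderson model on
trees, as in \cite{AM}, \cite{AW} and~\cite{AL}, those conclusions rest on averaging over a
continuously distributed potential; see Simon \& Wolff~\cite{SW}. Here there is no such potential,
and the density of states even has a dense set of atoms~\cite{CC}. Discrete disorder has been treated
on spherically symmetric trees~\cite{DFS}, where the problem becomes one dimensional.

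In Section~\ref{main}, we state our result, Theorem~\ref{thm}, and reduce it to two propositions.
The first, proved in Section~\ref{whole}, says that a small enough transmission rate implies
localization. It is the main new step. We grow the tree one vertex at a time, and follow the set of
spectral projections of a fixed vector. By interlacing, each projection is attained at an energy
determined by just one half of the line of descent leading to the new vertex. The other half is
independent of that energy, and so transmits very little. Testing one region at the eigenvalues of an
independent one is familiar from von Dreifus \& Klein~\cite{vDK}. Our integral formula for the
projections is used as in Aizenman \& Graf~\cite{AG}, and our use of integrality is in the spirit of
L\"uck~\cite{Lu}.

The second proposition, proved in Section~\ref{ray}, bounds the transmission rate uniformly in the
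energy. It relies on a spectral gap for a representation of ${\rm SL}_2(\R)$, an idea due to
Furstenberg~\cite{Fu} and developed by Shubin, Vakilian \& Wolff~\cite{SVW}, and on the Cauchy
projection, used on trees by Drogin \& Smart~\cite{DS}. Smoothing and group estimates also
underlie~\cite{BO}. Finally, in Section~\ref{perc}, we apply the theorem to percolation.

Let $\Gcal$ be a Galton--Watson tree with root $\varrho$, offspring distribution $(p_j,\,j\ge0)$ and
mean $b\in(1,\infty)$. We write $|\nu|$ for the generation of a vertex~$\nu$, and $\Gcal_n$ for the
subtree of vertices with $|\nu|\le n$. The children of each vertex are ordered, and each generation
is ordered lexicographically. For a forest~$S$, we denote its number of vertices by $|S|$ and its
adjacency operator by $A_S$:
$$
  (A_S\psi)(\nu)\ :=\ \sum_{\nu'\in S\colon \nu'\sim\nu}\psi(\nu').
$$
The operator $A_\Gcal$ is a.s.\ essentially self-adjoint on the finitely supported functions
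(Proposition~\ref{esa}), and $A$ denotes its closure. We use $\delta_x$ for the unit vector at~$x$,
$\chi_n$ for multiplication by the indicator of $\{|\nu|>n\}$, and $\HH$ for the open upper half
plane. Functions on a subtree are extended by zero, and inner products are antilinear in the first
argument.

\section{Galton--Watson trees near criticality}\label{main}

We need the shape of the tree to stay random as $b$ approaches~$1$, and so we make the following
assumption.

\medskip
\noindent{\bf Assumption 1.}\ {\sl For some integer $J\ge2$ and some $\theta>0$, we have
$p_0\ge\theta$ and $p_J\ge\theta$.}

\begin{theorem}\label{thm}
There are $\eps,\kappa>0$, depending only on $J$ and $\theta$, such that the following statements are
true whenever Assumption~1 holds and $1<b\le1+\eps$.
\begin{itemize}
\item[{\rm(i)}] For each $k\ge0$ and $x\in\Gcal_k$,
\begin{equation}\label{dyn}
  \E\Bigl[\,\sup_{|f|\le1}\|\chi_nf(A)\delta_x\|\ \Big|\ \Gcal_k\Bigr]\ \le\ Ce^{-\kappa n},
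  \qquad n\ge0,
\end{equation}
where the supremum is over complex Borel functions, and $C<\infty$ depends only on $\Gcal_k$ and the
offspring distribution.
\item[{\rm(ii)}] Almost surely, $\ell^2(\Gcal)$ has an orthonormal basis of eigenfunctions of~$A$,
each of which satisfies $\psi(\nu)=O(e^{-\kappa|\nu|})$.
\end{itemize}
\end{theorem}

Taking $f(\lambda)=e^{-\ii t\lambda}$ in \eqref{dyn} bounds the tails of a wave packet at all times
simultaneously. No moment of the offspring distribution is required beyond the first.

We first define transmission along a path. Let $\zeta_0,\zeta_{\ell+1}\in\HH$ and
$\zeta_1,\dots,\zeta_\ell\in\HH\cup\R$. Let $T=T(\zeta_0,\dots,\zeta_{\ell+1})$ be the tridiagonal
matrix with these diagonal entries, and with entries $-1$ next to the diagonal. If $T\psi=0$, then
$\Im\langle\psi,T\psi\rangle=0$ forces $\psi_0=0$, and hence $\psi=0$. Thus we can set
\begin{equation}\label{tau}
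  \tau(\zeta_0,\dots,\zeta_{\ell+1})\ :=\
  \frac{\sqrt{\Im\zeta_0\,\Im\zeta_{\ell+1}}}{|\det T|}.
\end{equation}
For $\psi=T^{-1}\delta_0$, we have $\psi_{\ell+1}=1/\det T$ and
$\Im\zeta_0|\psi_0|^2+\Im\zeta_{\ell+1}|\psi_{\ell+1}|^2\le|\psi_0|$, which shows that $\tau\le1/2$.
Physically, $4\tau^2$ is the probability that a wave fed in at one end is absorbed at the other.

Next, we describe the environment seen from a line of descent. For a vertex $v$ with $|v|=n$, let
$S_v$ be the tree consisting of $\Gcal_{n-1}$, of~$v$, and of the vertices of generation~$n$ that
precede~$v$. Let $\varrho=\s_0,\s_1,\dots,\s_n=v$ be the line of descent to~$v$. For $i<n$, let
$\Fcal_i$ be the forest formed, in $S_v$, by the children of $\s_i$ other than $\s_{i+1}$ and their
descendants.

We use $\hE$ for expectation under the size-biased law of these forests; see~\cite{LPP}. Under this
law, independently for each~$i<n$, the vertex $\s_i$ has $j$ children with probability $jp_j/b$, and
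$\s_{i+1}$ is chosen uniformly among them. The other children start independent Galton--Watson trees.
These are kept up to generation~$n$ of the whole tree for children preceding $\s_{i+1}$, and up to
generation $n-1$ for the rest. In particular, the $\Fcal_i$ are independent. For $z\in\HH$, define
\begin{equation}\label{xi}
  \xi_i(z)\ :=\ z-\sum_{\nu\in\Fcal_i\colon\nu\sim\s_i}(z-A_{\Fcal_i})^{-1}(\nu,\nu)\ \in\ \HH.
\end{equation}
The transmission rate is then
\begin{equation}\label{Lambda}
  \Lambda\ :=\ \limsup_{\ell\to\infty}\frac1\ell\ln\,\sup\,
  \hE\,\tau\bigl(w,\xi_{i+1}(z),\dots,\xi_{i+\ell}(z),w'\bigr),
\end{equation}
where the supremum is over all $z,w,w'\in\HH$, $i\ge0$ and $n>i+\ell$.

\begin{proposition}\label{criterion}
If
\begin{equation}\label{cond}
  \Lambda\ <\ -24\ln b,
\end{equation}
then {\rm(i)} and {\rm(ii)} of Theorem~\ref{thm} hold for every $0<\kappa<-\Lambda/24-\ln b$.
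\end{proposition}

\begin{proposition}\label{rate}
If Assumption~1 holds and $b\le2$, then $\Lambda\le-\gamma_0$, where
$$
  \gamma_0\ :=\ \tfrac15\,(\theta^{2J}/4)^5\,(400J^2)^{-2}.
$$
\end{proposition}

\begin{proofsect}{Proof of Theorem~\ref{thm}}
Combine the two propositions, taking $\ln(1+\eps)=\gamma_0/48$ and $\kappa=\gamma_0/50$.
\end{proofsect}

\section{From one line of descent to the whole tree}\label{whole}

In this section, we prove Proposition~\ref{criterion}. We begin with three deterministic statements.
The first bounds a resolvent entry by the transmission along any part of the path joining its two
arguments.

\begin{proposition}\label{path}
Let $S$ be a finite tree, and let $B={\rm diag}(\beta)-A_S$, with $\beta_\nu\in\HH$ for all~$\nu$.
Deleting the edges of a path $\nu_0,\dots,\nu_{\ell+1}$ leaves trees $S_i\ni\nu_i$. Let $B_i$ be the
restriction of $B$ to $S_i$, and set $\zeta_i:=1/B_i^{-1}(\nu_i,\nu_i)$. Then $\zeta_i\in\HH$ and,
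for $x\in S_0$ and $y\in S_{\ell+1}$,
$$
  \sqrt{\Im\beta_x\,\Im\beta_y}\ |B^{-1}(x,y)|\ \le\ \tau(\zeta_0,\dots,\zeta_{\ell+1}).
$$
\end{proposition}

\begin{proofsect}{Proof}
The matrices $B$ and $B_i$ are symmetric and have positive definite imaginary parts. Hence they are
invertible, and the diagonal entries of their inverses are non-zero. The function
$u_i:=\zeta_iB_i^{-1}\delta_{\nu_i}$ satisfies $u_i(\nu_i)=1$ and $B_iu_i=\zeta_i\delta_{\nu_i}$.
Taking the imaginary part of $\langle u_i,B_iu_i\rangle$ gives
\begin{equation}\label{ward}
  \Im\zeta_i\ =\ \sum_{\nu\in S_i}\Im\beta_\nu\,|u_i(\nu)|^2.
\end{equation}
With $T=T(\zeta_0,\dots,\zeta_{\ell+1})$, we have $B\sum_ic_iu_i=\sum_i(Tc)_i\delta_{\nu_i}$ for any
vector~$c$, and so $B^{-1}(y,\nu_0)=u_{\ell+1}(y)/\det T$. The restriction of $B^{-1}\delta_y$ to
$S_0$ is mapped by $B_0$ to a multiple of $\delta_{\nu_0}$, and is therefore a multiple of~$u_0$. By
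symmetry, it follows that $B^{-1}(x,y)=u_0(x)u_{\ell+1}(y)/\det T$. Now use \eqref{ward} for $i=0$
and $i=\ell+1$.
\end{proofsect}

For an integer $M\ge1$, let $\Sigma_M$ be the set of all eigenvalues of forests with at most $M$
vertices, and define $\Delta:=(2M)^{-M^2}$.

\begin{proposition}\label{sep}
Distinct points of $\Sigma_M$ are at distance at least $\Delta$.
\end{proposition}

\begin{proofsect}{Proof}
Their difference is a non-zero eigenvalue of a matrix $A_S\otimes I-I\otimes A_{S'}$. This is a
symmetric integer matrix of order at most $M^2$ and norm at most $2M$. The product of its non-zero
eigenvalues is, up to sign, a coefficient of its characteristic polynomial, and so has modulus at
least~$1$.
\end{proofsect}

For a finite tree $S$ containing a given vertex $x$, define
$$
  \varphi_S(t)\ :=\ \one_{(-\infty,t)}(A_S)\,\delta_x,\qquad
  \Rcal(S)\ :=\ \{\varphi_S(t)\colon t\in\R\}.
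$$
The set $\Rcal(S)$ has at most $|S|+1$ elements, among them $0$ and $\delta_x$. We now estimate the
effect on $\varphi_S(t)$ of removing a leaf $v\ne x$. For $0<\eta\le s$, let
$R_{\eta,s}:=({\rm diag}(\beta)-A_S)^{-1}$, where $\beta_v=t+\ii s$ and $\beta_\nu=t+\ii\eta$ for
$\nu\neq v$. Set
\begin{equation}\label{I}
  \tau_v(t,\eta,s)\ :=\ \sqrt{\eta s}\,|R_{\eta,s}(x,v)|,\qquad
  I_v(t)\ :=\ \iint_{\Delta^2\le\eta\le s\le\Delta^{-4}}\tau_v(t,\eta,s)\,
  \frac{\dd\eta\,\dd s}{\eta s}.
\end{equation}
The region of integration has measure $18\ln^2(1/\Delta)$ with respect to $\dd\eta\,\dd s/(\eta s)$.
Thus $\Delta$ will enter only through its logarithm, which is why Proposition~\ref{sep} is enough.

\begin{proposition}\label{leaf}
If $|S|\le M$ and ${\rm dist}(t,\Sigma_M)\ge\Delta/2$, then
$$
  \|\varphi_S(t)-\varphi_{S\setminus\{v\}}(t)\|\ \le\ I_v(t)+3\Delta.
$$
\end{proposition}

\begin{proofsect}{Proof}
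We have $R_{\eta,\eta}=(t+\ii\eta-A_S)^{-1}$. As $s\to\infty$, $R_{\eta,s}$ converges to
$R_{\eta,\infty}:=(t+\ii\eta-A_{S\setminus\{v\}})^{-1}\oplus0$. Since
$$
  \one_{(-\infty,t)}(\lambda)\ =\ \frac12+\frac1\pi\int_0^\infty\Re\frac1{t+\ii\eta-\lambda}\,\dd\eta,
  \qquad\lambda\ne t,
$$
it follows that
\begin{equation}\label{fermi}
  \|\varphi_S(t)-\varphi_{S\setminus\{v\}}(t)\|\ \le\
  \frac1\pi\int_0^\infty\|(R_{\eta,\eta}-R_{\eta,\infty})\delta_x\|\,\dd\eta.
\end{equation}
The integrand is at most $4/\Delta$, so the range $\eta<\Delta^2$ contributes at most $4\Delta$ to
the integral.

For the rest, note that
$\partial_sR_{\eta,s}\delta_x=-\ii R_{\eta,s}(v,x)\,R_{\eta,s}\delta_v$. The vector
$\psi=R_{\eta,s}\delta_v$ satisfies
$$
  \eta\|\psi\|^2+(s-\eta)|\psi(v)|^2\ =\ -\Im\psi(v)\ \le\ |\psi(v)|,
$$
so that $|\psi(v)|\le1/s$ and $\|\psi\|\le(\eta s)^{-1/2}$. Hence
\begin{equation}\label{interp}
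  \|(R_{\eta,\eta}-R_{\eta,\infty})\delta_x\|\ \le\
  \int_\eta^\infty\tau_v(t,\eta,s)\,\frac{\dd s}{\eta s}.
\end{equation}
If $u$ is the neighbour of $v$, then $(t+\ii s)R_{\eta,s}(v,x)=R_{\eta,s}(u,x)$. Because
$\|R_{\eta,s}\|\le1/\eta$, this gives $\tau_v\le(\eta s)^{-1/2}$. So, when \eqref{interp} is
integrated over $\eta\ge\Delta^2$, the range $s>\Delta^{-4}$ contributes at most
$$
  \int_{\Delta^2}^\infty\int_{\Delta^{-4}}^\infty(\eta s)^{-3/2}\,\dd s\,\dd\eta\ =\ 4\Delta.
$$
The right hand side of \eqref{fermi} is thus at most $(I_v(t)+8\Delta)/\pi$.
\end{proofsect}

\begin{proofsect}{Proof of Proposition~\ref{criterion}}
We condition throughout on $\Gcal_k$, and fix $x\in\Gcal_k$. Choose $\gamma$ with
$24(\kappa+\ln b)<\gamma<-\Lambda$. Constants $C$ may depend on $\gamma$, $\Gcal_k$ and the offspring
distribution. By \eqref{Lambda}, for all admissible values of the parameters,
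\begin{equation}\label{decay}
  \hE\,\tau\bigl(w,\xi_{i+1}(z),\dots,\xi_{i+\ell}(z),w'\bigr)\ \le\ Ce^{-\gamma\ell}.
\end{equation}
For $n\ge2k+4$, define
$$
  d_n\ :=\ \max_{\varphi\in\Rcal(\Gcal_n)}{\rm dist}\bigl(\varphi,\Rcal(\Gcal_{n-1})\bigr)\ \le\ 1.
$$
The main task is to show that
\begin{equation}\label{dn}
  \E\,d_n\ \le\ Cn^2b^ne^{-\gamma n/12}.
\end{equation}

Take $M:=\lceil e^{\gamma n/12}\rceil$ and $m:=\lfloor n/2\rfloor$. Adding the vertices of
generation~$n$ in order, and using the triangle inequality, we have
\begin{equation}\label{tele}
  d_n\ \le\ \sum_{|v|=n}d(v),\qquad
  d(v)\ :=\ \max_{\varphi\in\Rcal(S_v)}{\rm dist}\bigl(\varphi,\Rcal(S_v\setminus\{v\})\bigr).
\end{equation}
Let $\s_0,\dots,\s_n$ be the line of descent to $v$. Removing $\s_m$ splits $S_v$ into the forest
$L_v$ of proper descendants of $\s_m$ and the remaining tree $U_v$. For a forest~$F$, define the set
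of test energies
$$
  {\cal T}(F)\ :=\ \{\lambda\pm\Delta/2\colon\lambda\mbox{ is an eigenvalue of }A_F\}
$$
if $|F|\le M$, and let ${\cal T}(F)$ be empty otherwise. This set has at most $2M$ points. By
Proposition~\ref{sep}, each is at distance at least $\Delta/2$ from $\Sigma_M$.

Suppose that $|\Gcal_n|\le M$. The vectors $0$ and $\delta_x$ contribute nothing to $d(v)$. Any other
element of $\Rcal(S_v)$ is the constant value of $\varphi_{S_v}$ on an interval $(\lambda',\lambda'')$
between consecutive distinct eigenvalues of $A_{S_v}$. Now $A_{U_v}\oplus A_{L_v}$ is obtained from
$A_{S_v}$ by deleting one row and the corresponding column. By Cauchy's interlacing theorem, it has
an eigenvalue $\lambda\in[\lambda',\lambda'']$, and, by Proposition~\ref{sep}, one of the points
$\lambda\pm\Delta/2$ lies in $(\lambda',\lambda'')$. Proposition~\ref{leaf} therefore gives
\begin{equation}\label{dv}
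  d(v)\ \le\ 3\Delta+Z_v,\qquad
  Z_v\ :=\ \sum_{t\in{\cal T}(U_v)}I_v(t)+\sum_{t\in{\cal T}(L_v)}I_v(t).
\end{equation}

Summing over the offspring numbers and the positions of the chosen children along the line of
descent, we have the many-to-one identity
\begin{equation}\label{many}
  \E\sum_{|v|=n}Z_v\ =\ b^{n-k}\sum_{|\s_k|=k}\hE\,Z_{\s_n}.
\end{equation}
On the right, $\Fcal_k,\dots,\Fcal_{n-1}$ have the size-biased law of Section~\ref{main}. They are
independent of one another, and of the part of $S_{\s_n}$ that is not descended from~$\s_k$. We treat
the two sums in $Z_v$, $v=\s_n$, separately.

For the first, condition on everything except $\Fcal_{m+1},\dots,\Fcal_{n-1}$. This fixes $U_v$, and
hence its test energies. For such an energy $t$, and for $z=t+\ii\eta$, apply Proposition~\ref{path}
to the path $\s_m,\dots,\s_n$. By the Schur complement formula, the values $\zeta$ at its interior
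vertices are those in~\eqref{xi}, so that
$$
  \tau_v(t,\eta,s)\ \le\ \tau\bigl(w,\xi_{m+1}(z),\dots,\xi_{n-1}(z),t+\ii s\bigr),
$$
where $w\in\HH$ is fixed by the conditioning and by~$z$.

For the second, condition on everything except $\Fcal_{k+1},\dots,\Fcal_{m-1}$. This fixes $L_v$ and
its test energies. Using the path $\s_k,\dots,\s_m$, we get
$$
  \tau_v(t,\eta,s)\ \le\ \tau\bigl(w,\xi_{k+1}(z),\dots,\xi_{m-1}(z),w'\bigr),
$$
where $w,w'\in\HH$ are fixed by the conditioning and by $z$ and~$s$.

In either case, \eqref{decay} shows that the conditional expectation of $\tau_v(t,\eta,s)$ is at most
$Ce^{-\gamma n/2}$, for every $\eta$ and $s$. Integrating as in \eqref{I}, and summing over the test
energies, we obtain
$$
  \hE\,Z_{\s_n}\ \le\ CM\ln^2(1/\Delta)\,e^{-\gamma n/2}\ =\ CM^5\ln^2(2M)\,e^{-\gamma n/2}.
$$
Markov's inequality gives $\PP(|\Gcal_n|>M)\le Cb^n/M$. Thus, from \eqref{tele}--\eqref{many},
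$$
  \E\,d_n\ \le\ Cb^n/M+3M\Delta+Cb^nM^5\ln^2(2M)\,e^{-\gamma n/2},
$$
and \eqref{dn} follows from the choice of $M$.

We now pass to the infinite tree. Let $\mu$ be the spectral measure of $A$ at $\delta_x$, let
$\Theta:=\{t\colon\mu(\{t\})=0\}$, and put $\varphi(t):=\one_{(-\infty,t)}(A)\delta_x$. Since
$A_{\Gcal_r}\psi\to A\psi$ on a core, $f(A_{\Gcal_r})\to f(A)$ strongly as $r\to\infty$, for every
bounded continuous~$f$ (\cite{RS}, Theorems VIII.25 and VIII.20). Approximating the indicator by
continuous functions shows that $\varphi_{\Gcal_r}(t)\to\varphi(t)$ for $t\in\Theta$. Hence
\begin{equation}\label{near}
  {\rm dist}\bigl(\varphi(t),\Rcal(\Gcal_n)\bigr)\ \le\ D_n\ :=\ \sum_{r>n}d_r,\qquad t\in\Theta.
\end{equation}

Write $N_n:=|\Gcal_n|+1$. For $\psi\in\Rcal(\Gcal_n)$, let
$\Theta_\psi:=\{t\in\Theta\colon\|\varphi(t)-\psi\|\le D_n\}$. If $t<t'$ both belong to
$\Theta_\psi$, then
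$$
  \mu((t,t'))\ =\ \|\varphi(t')-\varphi(t)\|^2\ \le\ 4D_n^2.
$$
So the interior of the convex hull of $\Theta_\psi$ has $\mu$-measure at most $4D_n^2$. By
\eqref{near}, and because $\Theta$ is dense, the closures of these hulls cover~$\R$. There are at
most $N_n$ of them, and so the set $F_n$ of their finite endpoints satisfies
\begin{equation}\label{atoms}
  |F_n|\ \le\ 2N_n,\qquad\mu(\R\setminus F_n)\ \le\ 4N_nD_n^2.
\end{equation}
The elements of $\Rcal(\Gcal_n)$ are supported in $\Gcal_n$, so that $\|\chi_n\varphi(t)\|\le D_n$
for $t\in\Theta$. Each vector $\one_{\{\lambda\}}(A)\delta_x$ is a limit of differences of two such
$\varphi(t)$, and therefore $\|\chi_n\one_{\{\lambda\}}(A)\delta_x\|\le2D_n$. Splitting $f$ into its
parts on $F_n$ and off $F_n$, we find that
\begin{equation}\label{sup}
  \sup_{|f|\le1}\|\chi_nf(A)\delta_x\|\ \le\ 4N_nD_n+2\sqrt{N_n}\,D_n\ \le\ 6N_nD_n.
\end{equation}
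The left hand side is also at most $1$. By the Cauchy--Schwarz inequality and \eqref{dn},
\begin{equation}\label{final}
  \E\min\{1,6N_nD_n\}\ \le\ (6\,\E N_n\,\E D_n)^{1/2}\ \le\ Cnb^ne^{-\gamma n/24}.
\end{equation}
This proves (i), in fact with an exponent larger than $\kappa$.

By \eqref{final} and the Borel--Cantelli lemma, $N_nD_n=O(e^{-\kappa n})$ a.s. It then follows from
\eqref{atoms} that $\mu$ is purely atomic, and from \eqref{sup} that each vector
$\one_{\{\lambda\}}(A)\delta_x$ is $O(e^{-\kappa|\nu|})$. Almost surely, this is true for all $k$ and
all $x\in\Gcal_k$. Thus $A$ has pure point spectrum. Its eigenspace for $\lambda$ is the closed span
of the vectors $\one_{\{\lambda\}}(A)\delta_x$, $x\in\Gcal$, and the Gram--Schmidt procedure, which
only takes finite linear combinations, gives the basis in~(ii).
\end{proofsect}

\section{Transmission along a line of descent}\label{ray}

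We now prove Proposition~\ref{rate}. The bound has to hold for all $w,w'\in\HH$, however close to the
real axis, and the $\xi_i(z)$ have no moments that are bounded uniformly in~$z$. Both difficulties
are avoided by writing $\tau$ as a matrix coefficient of a unitary representation.

For $g\in{\rm SL}_2(\R)$, let $\Pi(g)$ be the unitary operator $f\mapsto f\circ g^{-1}$ on
$L^2(\R^2)$. For $\xi\in\R$ and $w\in\HH$, define
$$
  g_\xi\ :=\ \begin{pmatrix}\xi&-1\\1&0\end{pmatrix},\qquad
  \phi_w(y_1,y_2)\ :=\ \sqrt{2/\pi}\,\exp\Bigl\{-\frac{|y_1-wy_2|^2}{\Im w}\Bigr\}.
$$
Direct calculation and Gaussian integration give
\begin{equation}\label{gauss}
  \Pi(g)\phi_w\ =\ \phi_{gw},\qquad
  \langle\phi_w,\phi_{w'}\rangle\ =\ \frac{2\sqrt{\Im w\,\Im w'}}{|w-\overline{w'}|},
\end{equation}
where $g$ acts on $\HH$ as a M\"obius map. In particular, $\|\phi_w\|=1$.

Let $\xi_1,\dots,\xi_\ell$ be real, and write $g:=g_{\xi_\ell}\cdots g_{\xi_1}$ and
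$(Q,Q')^\top:=g\,(w,1)^\top$. Then $gw=Q/Q'$ and $\Im gw=\Im w/|Q'|^2$. The recurrence for tridiagonal
determinants gives
$$
  \det T(w,\xi_1,\dots,\xi_\ell,w')\ =\ w'Q-Q'\ =\ w'Q'\,(gw-1/w').
$$
With $w'':=1/\overline{w'}\in\HH$, it follows from \eqref{tau} and \eqref{gauss} that
\begin{equation}\label{coeff}
  \tau(w,\xi_1,\dots,\xi_\ell,w')\ =\
  \tfrac12\,\bigl\langle\phi_{w''},\Pi(g_{\xi_\ell})\cdots\Pi(g_{\xi_1})\phi_w\bigr\rangle.
\end{equation}

\begin{proofsect}{Proof of Proposition~\ref{rate}}
Fix $z,w,w',i$ and $n$ as in \eqref{Lambda}. Let $Y_j$ be standard Cauchy variables, independent of
one another and of the forests, and set
$$
  X_j\ :=\ \Re\xi_j(z)+Y_j\Im\xi_j(z).
$$
As a function of any one of its interior arguments, $1/\det T$ is analytic in $\HH$ and continuous on
$\HH\cup\R$. It is also bounded, since $\tau\le1/2$. Applying the Poisson formula to each argument in
turn, and then using \eqref{coeff} and independence, we get
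\begin{equation}\label{product}
\begin{aligned}
  \hE\,\tau\bigl(w,\xi_{i+1}(z),\dots,\xi_{i+\ell}(z),w'\bigr)
  &\ \le\ \hE\,\tau(w,X_{i+1},\dots,X_{i+\ell},w')\\
  &\ \le\ \tfrac12\,\|P_{i+\ell}\cdots P_{i+1}\|,
\end{aligned}
\end{equation}
where $P_j:=\hE\,\Pi(g_{X_j})$ is a contraction. It is thus enough to show that
\begin{equation}\label{block}
  \|P_{j+5}\cdots P_{j+1}\|\ \le\ 1-5\gamma_0\qquad\mbox{if }j+5\le n-3,
\end{equation}
because the product in \eqref{product} contains $\lfloor(\ell-2)/5\rfloor$ disjoint blocks of this
form.

We single out two possibilities for a forest $\Fcal_r$ with $r\le n-3$. In the first, it consists of
$J-1$ childless vertices. In the second, it consists of $J-2$ childless vertices, together with one
vertex having $J$ childless children. Neither is affected by the truncation at generation $n-1$ or
$n$. Since $Jp_J/b\ge\theta$, each has probability at least $q:=\theta^{2J}$. The corresponding
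values of $\xi_r(z)$, and their difference, are
$$
  \xi'\ =\ z-\frac{J-1}z,\qquad\xi''\ =\ z-\frac{J-2}z-\frac z{z^2-J},\qquad
  a\ :=\ \xi'-\xi''\ =\ \frac J{z(z^2-J)}.
$$
We can therefore generate $\xi_r(z)$ as follows. With probability $2q$, the index $r$ is
\emph{marked}, and a fair coin chooses between $\xi'$ and $\xi''$. Otherwise, $\xi_r(z)$ is drawn from
what remains of its distribution. For a complex number $c$, let $E_r(c)$ be the event that
$|Y_r|\ge1$ and $Y_r\Re c\,\Im c\ge0$. This event has probability at least $1/4$, and on it
$|\Re c+Y_r\Im c|\ge|c|$.

Suppose first that $|z|\le2J$, so that $|a|\ge1/(10J^2)$. Let $E$ be the event that, for $r=j+1$ and
$r=j+2$, the index $r$ is marked and $E_r(a)$ occurs. Condition on everything except the two coins at
these indices. On $E$, each of $X_{j+1}$ and $X_{j+2}$ is then uniform on two points at distance at
least $|a|$. Proposition~\ref{gap} in the Appendix applies to these two factors, with
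$\omega\ge1/(10J^2)$.

Now suppose that $|z|>2J$, so that $|a|\ge|z|^{-3}$ and $|\xi'|\ge|z|/2\ge2$. Let $E$ be the event
that $r$ is marked and $E_r(a)$ occurs for $r=j+1$ and $r=j+5$, and that $\xi_r(z)=\xi'$ and
$E_r(\xi')$ occurs for the three indices in between. Condition on everything except the coins at
$j+1$ and $j+5$. On $E$, the top left entry of $g_{X_{j+4}}g_{X_{j+3}}g_{X_{j+2}}$ has modulus
$$
  |X_{j+2}X_{j+3}X_{j+4}-X_{j+2}-X_{j+4}|\ \ge\ \tfrac12|X_{j+2}X_{j+3}X_{j+4}|\ \ge\ |z|^3/16.
$$
So Proposition~\ref{gap} applies with $\omega\ge1/16\ge1/(10J^2)$.

In both cases, $E$ has probability at least $(q/4)^5$, and $\lceil2/\omega\rceil\le20J^2$. The
conditional expectation of $\Pi(g_{X_{j+5}}\cdots g_{X_{j+1}})$ thus has norm at most
$1-(400J^2)^{-2}$ on~$E$, and at most $1$ otherwise. This proves \eqref{block}.
\end{proofsect}

\section{Quantum percolation}\label{perc}

Let $K\ge2$, and keep each edge of the $(K+1)$-regular tree independently with probability~$p$.
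Infinite clusters exist exactly when $Kp>1$. Let $H_p$ be the adjacency operator of the resulting
graph.

\begin{corollary}\label{bethe}
There are absolute constants $\eps,\kappa>0$ with the following property. If $1<Kp\le1+\eps$, then
$H_p$ a.s.\ has pure point spectrum, with an orthonormal basis of exponentially decaying
eigenfunctions. Moreover, for every vertex $x$ and all $n\ge0$,
$$
  \E\Bigl[\,\sup_{t\in\R}\sum_{y\colon{\rm dist}(x,y)>n}
     |\langle\delta_y,e^{-\ii tH_p}\delta_x\rangle|^2\Bigr]\ \le\ C(K,p)\,e^{-\kappa n}.
$$
\end{corollary}

\begin{proofsect}{Proof}
Given its first generation, for which there are finitely many possibilities, the cluster of $x$
continues as a Galton--Watson tree with the binomial $(K,p)$ offspring distribution. The proof of
Proposition~\ref{criterion} was conditional on $\Gcal_k$, and so applies with $k=1$. If
$1<Kp\le1.1$, then
$$
  p_0\ \ge\ (1-1.1/K)^K\ \ge\ \frac15,\qquad p_2\ \ge\ \frac{K-1}{2K}\,p_0\ \ge\ \frac1{20}.
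$$
Thus Assumption~1 holds with $J=2$ and $\theta=1/20$, whatever the value of $K$. Since $x$ is
arbitrary and $H_p$ is the direct sum of the adjacency operators of the clusters, the corollary
follows as for Theorem~\ref{thm}.
\end{proofsect}

The same proof applies to site percolation.

\begin{example}
{\rm The Poisson Galton--Watson tree with mean $c$ is the local limit of the Erd\H os--R\'enyi graph
$G(n,c/n)$. For $1<c\le1.1$, it satisfies Assumption~1 with $J=2$ and $\theta=1/20$. Hence the
conclusions of Theorem~\ref{thm} hold for all $c$ in an interval to the right of~$1$.}
\end{example}

\begin{example}
{\rm Consider bond percolation on any Galton--Watson tree with mean $m\in(1,\infty)$, with or without
leaves. The cluster of the root is a Galton--Watson tree with mean $mp$. Its offspring probabilities
$p_0$ and $p_2$ are continuous in~$p$, and positive at $p=1/m$. Hence the conclusions of
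Theorem~\ref{thm} hold for all $p$ in an interval to the right of the threshold $1/m$.}
\end{example}

\begin{remark}
{\rm Percolation clusters carry many finitely supported eigenfunctions \cite{KE,CC}, but these do not
account for Corollary~\ref{bethe}. Their eigenvalues lie in the countable set $\bigcup_M\Sigma_M$,
whereas Bordenave, Sen \& Vir\'ag~\cite{BSV} show that the expected spectral measure of $H_p$ has a
non-zero continuous part whenever $Kp>1$. So, with positive probability, some eigenvalues in
Corollary~\ref{bethe} have only eigenfunctions of infinite support.}
\end{remark}

\begin{remark}
{\rm The value of $\eps$ given by the proof is very small, and we have not tried to optimize the
constant $24$ in~\eqref{cond}. The argument does not locate the quantum percolation threshold. Nor
does it establish localization of the eigenvectors of $G(n,c/n)$ itself, because
Proposition~\ref{path} requires the graph to be a tree.}
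\end{remark}

\section{Appendix}

The first proposition is a quantitative form of the classical ping-pong argument for two shears.

\begin{proposition}\label{gap}
Let $X$ and $X'$ be independent, and uniformly distributed on the real pairs $\{\alpha,\alpha+a\}$
and $\{\alpha',\alpha'+a'\}$. Let $h\in{\rm SL}_2(\R)$, and suppose that
$\omega:=|h_{11}|\sqrt{|aa'|}>0$. Then, with $r:=\lceil2/\omega\rceil$,
$$
  \|\E\,\Pi(g_{X'}\,h\,g_X)\|\ \le\ 1-\frac1{400r^2}.
$$
\end{proposition}

\begin{proofsect}{Proof}
Define
$$
  u_1\ :=\ \begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad
  u_2\ :=\ h^{-1}\begin{pmatrix}1&0\\-a'&1\end{pmatrix}h,\qquad U_i\ :=\ \Pi(u_i).
$$
Then $g_{\alpha+a}=u_1g_\alpha$ and $g_{\alpha'+a'}h=g_{\alpha'}hu_2$, so the norm in question is that
of $\frac14(I+U_2)(I+U_1)$. On $\R^2$, use the coordinates $s_1:=\sqrt{|a'/a|}\,(hy)_1$ and
$s_2:=y_2$, which is possible because $h_{11}\ne0$. In these coordinates,
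$$
  u_1\colon(s_1,s_2)\mapsto(s_1\pm\omega s_2,\,s_2),\qquad
  u_2\colon(s_1,s_2)\mapsto(s_1,\,s_2\pm\omega s_1),
$$
for some choice of signs. Let $V_1:=\{|s_1|<|s_2|\}$ and $V_2:=\{|s_2|<|s_1|\}$. Since $r\omega\ge2$,
the sets $V_i$, $u_i^rV_i$ and $u_i^{-r}V_i$ are disjoint, for each~$i$.

Let $\|f\|=1$, and put $e_i:=\|U_if-f\|$. For at least one $i$, we have $\|f\one_{V_i}\|^2\ge1/2$.
For this $i$, the norm of $f$ on one of the sets $u_i^{\pm r}V_i$ is at most $1/2$. That norm is also
at least $\|f\one_{V_i}\|-re_i$, because $\|U_i^{\mp r}f-f\|\le re_i$. Hence
$$
  \max\{e_1,e_2\}\ \ge\ \frac1r\Bigl(\frac1{\sqrt2}-\frac12\Bigr)\ \ge\ \frac1{5r}.
$$
Now set $f_1:=(f+U_1f)/2$, $f_2:=(f_1+U_2f_1)/2$ and $e':=\|U_2f_1-f_1\|$. Since $\|f-f_1\|=e_1/2$, we
have $e_2\le e'+e_1$, and so $e_1+e'\ge1/(5r)$. Two applications of the parallelogram law give
$$
  \|f_2\|^2\ =\ 1-\frac{e_1^2+(e')^2}4\ \le\ 1-\frac1{200r^2},
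$$
and the result follows on taking square roots.
\end{proofsect}

The second proposition is known; see Bordenave, Lelarge \& Salez~\cite{BLS}. We give the short proof.

\begin{proposition}\label{esa}
If $b<\infty$, then $A_\Gcal$ is a.s.\ essentially self-adjoint on the finitely supported functions.
\end{proposition}

\begin{proofsect}{Proof}
Choose $L$ such that $\sum_{j>L}jp_j<1$. Starting from $\Gcal_n$, repeatedly add all the children of
any vertex already included that has more than $L$ children. The added vertices form subcritical
branching processes, so we a.s.\ end with a finite tree~$S$. Every vertex of $S$ with a child outside
$S$ has at most $L$ children, and has generation at least~$n$. If $\psi\in\ell^2(\Gcal)$ solves
$A_\Gcal\psi=\pm\ii\psi$, then
$$
  \sum_{\nu\in S}|\psi(\nu)|^2\ =\
  \Bigl|\Im\sum_{\nu\in S,\ \nu'\notin S,\ \nu\sim\nu'}\overline{\psi(\nu)}\psi(\nu')\Bigr|
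  \ \le\ \sqrt L\,\|\chi_{n-1}\psi\|^2.
$$
Letting $n\to\infty$ shows that $\psi=0$, so both deficiency indices vanish.
\end{proofsect}

\end{document}
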